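\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amsthm,amssymb,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\def\R{\mathbb R}
\def\H{\mathbb H}
\def\lam{\lambda}
\def\na{\nabla}
\numberwithin{equation}{section}

\title{Ginzburg--Landau vortices of least energy in the Euclidean and hyperbolic planes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\renewcommand{\thefootnote}{}
\footnote{\emph{Mathematics Subject Classification}: 35Q56, 35B06, 58E15.}
\footnote{\emph{Key words and phrases}: Abelian Higgs model, Jaffe--Taubes conjecture, rearrangement, hyperbolic plane.}

\begin{abstract}
We determine the global minimizers of the magnetic Ginzburg--Landau energy on $\R^2$ in the whole attractive range $0<\lam<1$. In every degree $N\neq0$ the minimizer exists, is unique up to translations and gauge transformations, and is a rotationally symmetric $N$-vortex. This settles the attractive case of the Jaffe--Taubes conjecture for energy minimizers. Existence and symmetry also hold in the hyperbolic plane, and we obtain a sharp lower bound for the energy on every Cartan--Hadamard surface. As a consequence, the least energy per vortex decreases strictly with the degree.
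\end{abstract}

\section{Introduction}
For $c\geq0$, let $\H^2_c$ be the complete simply connected surface of curvature $-c^2$, so that $\H_0^2=\R^2$. More generally, let $M$ be a complete simply connected oriented surface of Gauss curvature $K\leq -c^2$, with area element $dV$. A \emph{configuration} on $M$ consists of a smooth complex function $\phi$ and a smooth real one-form $A$. We write $d_A=d-iA$ and $dA=B\,dV$. The Ginzburg--Landau, or Abelian Higgs, energy with coupling constant $\lam>0$ is
\begin{equation}\label{eq:E}
E(\phi,A)=\frac12\int_M\Big(|d_A\phi|^2+B^2+\frac\lam4(1-|\phi|^2)^2\Big)dV.
\end{equation}
It is invariant under the gauge transformations $(\phi,A)\mapsto(e^{i\chi}\phi,A+d\chi)$. Let $\mathcal C_N(M)$ be the set of configurations of finite energy such that $|\phi|\to1$ at infinity and $\phi$ has winding number $N$ on large circles. The map $(\phi,A)\mapsto(\bar\phi,-A)$ reverses the degree, so we only consider $N\geq1$. Put
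\[
E_N(c)=\inf\{E(\phi,A):(\phi,A)\in\mathcal C_N(\H^2_c)\}.
\]
Let $(r,\vartheta)$ be polar coordinates about $x_0\in\H_c^2$, and let $s$ be the area of the disc of radius $r$. A \emph{symmetric $N$-vortex} centered at $x_0$ is a critical point of $E$ of the form
\begin{equation}\label{eq:vortex}
\phi=f(s)e^{iN\vartheta},\qquad A=\Big(N-\frac{b(s)}{2\pi}\Big)d\vartheta,\qquad f\geq0,\quad b(0)=2\pi N.
\end{equation}
On $\R^2$, Plohr \cite{Plohr} and Berger and Chen \cite{BC} constructed such solutions for all $N$ and $\lam$ by minimizing among configurations of this form.

The minimization problem in all of $\mathcal C_N(\R^2)$ is understood for $\lam=1$. In that case Bogomol'nyi's inequality \cite{Bog} reads $E\geq\pi N$, and Taubes \cite{Taubes} showed that equality is attained with the $N$ zeros of $\phi$ at arbitrary positions. For $\lam\neq1$, vortices are expected to attract each other if $\lam<1$ and to repel each other if $\lam>1$; see the numerical work of Jacobs and Rebbi \cite{JR}. Jaffe and Taubes \cite[Chapter III]{JT} stated this picture as conjectures, which are also discussed in \cite{Riv}. For $\lam<1$ it predicts that, in each degree, the stable state is a single symmetric vortex. In particular this vortex should be the minimizer in $\mathcal C_N(\R^2)$.

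Gustafson and Sigal \cite{GS} proved that the symmetric vortices are linearly stable if $\lam<1$ or $N=1$, and unstable if $\lam>1$ and $N\geq2$. Gustafson \cite{Gus} deduced their dynamical stability in the stable cases. These results concern configurations close to the vortex. As for global minimizers, Rivi\`ere \cite{Riv} proved that for sufficiently large $\lam$ they exist only in degrees $0,\pm1$, and are symmetric. We know of no earlier proof of global minimality throughout the attractive range, even for $N=1$. Our first result provides one.

\begin{theorem}\label{plane}
Let $0<\lam<1$ and $N\geq1$. The energy has a minimizer in $\mathcal C_N(\R^2)$. It is unique up to translations and gauge transformations, and in a suitable gauge it is a symmetric $N$-vortex.
\end{theorem}

For $N\geq2$ the range of $\lam$ is optimal, by the results of \cite{Taubes} and \cite{GS} recalled above. Theorem \ref{plane} is a statement about global minimizers. We do not classify local minimizers, and we do not treat $\lam>1$. Uniqueness of the radial profile was proved by Alama, Bronsard and Giorgi \cite{ABG} when $\lam$ is large compared with $N^2$.

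Vortices in the hyperbolic plane go back to Witten \cite{Witten}, who found the self-dual ones explicitly for one value of the curvature. Our second result covers every curvature, and it compares variable curvature with constant curvature.

\begin{theorem}\label{surface}
Let $0<\lam<1$, $N\geq1$ and $c\geq0$. Then $E_N(c)$ is attained by a symmetric $N$-vortex. If $M$ is a complete simply connected surface with $K\leq-c^2$, then
\begin{equation}\label{eq:main}
E(\phi,A)\geq E_N(c),\qquad(\phi,A)\in\mathcal C_N(M).
\end{equation}
If equality holds, then $M$ is isometric to $\H^2_c$ and $(\phi,A)$ is gauge equivalent to a symmetric $N$-vortex.
\end{theorem}

The attraction of vortices then takes the following form.

\begin{corollary}\label{binding}
Let $0<\lam<1$. The quantity $E_N(c)/N$ is strictly decreasing in $N\geq1$ and strictly increasing in $c\geq0$. In particular,
\[
E_{N_1+N_2}(c)<E_{N_1}(c)+E_{N_2}(c),\qquad N_1,N_2\geq1.
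\]
\end{corollary}

Let us describe the proofs. We use the same variable as Nguyen \cite{Nguyen}, who obtained sharp Poincar\'e--Sobolev inequalities in hyperbolic space. After a rearrangement, he takes the enclosed volume as the independent variable. All terms without derivatives are then the same in every geometry. The geometry enters only through the perimeter as a function of the volume, and one has to show that an excess of perimeter raises the energy. In $\H_c^2$ a disc of area $s$ has squared perimeter
\[
w_c(s)=4\pi s+c^2s^2,
\]
and the energy of \eqref{eq:vortex} equals $F_{w_c}(f,b)$, where
\begin{equation}\label{eq:F}
F_w(f,b)=\frac12\int_0^\infty\Big(wf'^2+\frac{f^2b^2}{w}+b'^2+\frac\lam4(1-f^2)^2\Big)ds.
\end{equation}
We shall see that an arbitrary configuration has energy at least $F_w(f,b)$ for some pair $(f,b)$ and some weight $w\geq w_c$. Thus lack of symmetry and additional negative curvature both appear as an excess $w-w_c$. The difficulty is that this excess raises the first term of \eqref{eq:F} but lowers the second, so no comparison holds for a fixed pair. It does hold after minimization.

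Call a measurable weight $w$ \emph{admissible} if $\varepsilon s\leq w(s)\leq\varepsilon^{-1}(s+s^2)$ for some $\varepsilon>0$. For $\nu>0$, let $X_\nu$ be the set of pairs $(f,b)$ of real functions, locally absolutely continuous on $(0,\infty)$ and on $[0,\infty)$ respectively, with $b(0)=\nu$. Put $m_\nu(w)=\inf_{X_\nu}F_w$.

\begin{theorem}\label{keytool}
Let $0<\lam<1$ and $\nu>0$. Let $w$ and $\tilde w$ be admissible weights with $w\leq\tilde w\leq Cw$ for some constant $C$. Then
\[
m_\nu(w)\leq m_\nu(\tilde w),
\]
and equality holds only if $w=\tilde w$ almost everywhere.
\end{theorem}

Two further ideas come from earlier work. Erd\H os \cite{Erdos} proved the Faber--Krahn inequality for a constant magnetic field by combining the isoperimetric inequality with the flux through level sets of the modulus, and then comparing radial problems. Our argument is a nonlinear counterpart of his, in which the field is an unknown. Level sets of the modulus were also used for lower bounds on vortex energies by Sandier \cite{Sandier}. Secondly, the pointwise inequality behind Theorem \ref{keytool} (Lemma \ref{keyestimate}) appears for the weight $w_0$ in the stability analysis of \cite{GS}. We need it for every admissible weight.

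Section 2 recalls the geometric facts that we use and reduces the energy to \eqref{eq:F}. Theorem \ref{keytool} is proved in Section 3. Section 4 contains the proofs of Theorems \ref{plane} and \ref{surface} and of Corollary \ref{binding}. From now on $0<\lam<1$.

\section{Preliminaries}
Let $M$ be a complete simply connected surface with $K\leq-c^2$. We use two classical facts (see \cite{BZ,Chavel}). The first is the isoperimetric inequality of Weil and Bol: every bounded open set $\Omega\subset M$ with smooth boundary satisfies
\begin{equation}\label{eq:iso}
\operatorname{length}(\partial\Omega)^2\geq w_c(V(\Omega)).
\end{equation}
The second is G\"unther's comparison theorem: a geodesic disc in $M$ has at least the area of the disc of the same radius in $\H_c^2$, with equality only if $K=-c^2$ in the disc.

Fix $(\phi,A)\in\mathcal C_N(M)$ with $N\geq1$, and put $\rho=|\phi|$. Where $\phi\neq0$, write locally $\phi=\rho e^{i\theta}$. The one-form $j=d\theta-A$ is well defined on $\{\rho>0\}$, and
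\begin{equation}\label{eq:polar}
|d_A\phi|^2=|\na\rho|^2+\rho^2|j|^2.
\end{equation}
Since $N\neq0$, the function $\rho$ has a zero, so it takes every value in $[0,1)$. For $t<1$ the set $\Omega_t=\{\rho<t\}$ is bounded. The function $\mu(t)=V(\Omega_t)$ is therefore finite on $[0,1)$. It is strictly increasing and left continuous on $[0,1]$. The increasing rearrangement
\[
f(s)=\sup\{t\in[0,1]:\mu(t)\leq s\},\qquad s\geq0,
\]
is continuous and nondecreasing, with $f(0)=0$ and $f(\infty)=1$. Moreover
\begin{equation}\label{eq:equi}
\{s\geq0:f(s)<t\}=[0,\mu(t)),\qquad 0<t\leq1.
\end{equation}

Let $\mathcal R$ be the set of regular values of $\rho$ in $(0,1)$. It is open, and it has full measure by Sard's theorem. For $t\in\mathcal R$ let $L(t)$ be the length of $\partial\Omega_t=\{\rho=t\}$, and put
\[
Q(t)=\int_{\partial\Omega_t}|\na\rho|\,d\ell.
\]
The function $\mu$ is smooth on $\mathcal R$, with $\mu'(t)=\int_{\partial\Omega_t}|\na\rho|^{-1}d\ell>0$. On the open set $S=\mu(\mathcal R)$ we have $f=\mu^{-1}$, whence $\int_Sf'\,ds=1$. This is the total increase of $f$. Consequently $f$ is absolutely continuous, and $f'=0$ almost everywhere outside $S$. Define
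\begin{equation}\label{eq:w}
w(\mu(t))=Q(t)\mu'(t)\quad\text{for }t\in\mathcal R,\qquad w=\infty\quad\text{outside }S.
\end{equation}
The Cauchy--Schwarz inequality and \eqref{eq:iso} give
\begin{equation}\label{eq:chain}
w(\mu(t))\geq L(t)^2\geq w_c(\mu(t)),\qquad t\in\mathcal R.
\end{equation}
Thus $w\geq w_c$. Whenever a weight is infinite on a set where $f'=0$ almost everywhere, the first two terms of \eqref{eq:F} are taken to be zero on that set.

\begin{proposition}\label{reduction}
There is a function $b$ such that $(f,b)\in X_{2\pi N}$ and
\[
E(\phi,A)\geq F_w(f,b).
\]
\end{proposition}

\begin{proof}
Let $\eta$ be a bounded Borel function with compact support in $[0,1)$. By \eqref{eq:equi},
\[
\Big|\int_M\eta(\rho)B\,dV\Big|\leq\|B\|_{L^2(M)}\|\eta(f)\|_{L^2(0,\infty)}.
\]
The Riesz representation theorem yields $\beta\in L^2(0,\infty)$ with $\|\beta\|_{L^2}\leq\|B\|_{L^2}$ and $\int_M\eta(\rho)B\,dV=\int_0^\infty\eta(f)\beta\,ds$ for all such $\eta$. Put $b(s)=2\pi N-\int_0^s\beta$. Then
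\begin{equation}\label{eq:lower}
\int_0^\infty b'^2ds\leq\int_MB^2dV,\qquad\int_0^\infty(1-f^2)^2ds\leq\int_M(1-\rho^2)^2dV,
\end{equation}
where the second inequality follows from \eqref{eq:equi}.

Let $t\in\mathcal R$. All zeros of $\phi$ lie in $\Omega_t$, so the closed form $d\theta$ has integral $2\pi N$ over the oriented boundary $\partial\Omega_t$. This is true however many components and holes $\Omega_t$ has. Stokes' theorem and the choice $\eta=\mathbf 1_{[0,t)}$ give
\begin{equation}\label{eq:circ}
\int_{\partial\Omega_t}j=2\pi N-\int_{\Omega_t}B\,dV=b(\mu(t)).
\end{equation}
Hence, by the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:current}
\int_{\partial\Omega_t}\frac{|j|^2}{|\na\rho|}\,d\ell\geq\frac{b(\mu(t))^2}{Q(t)}.
\end{equation}
Using \eqref{eq:polar}, the coarea formula and the substitution $s=\mu(t)$, we obtain
\[
\int_M|d_A\phi|^2dV\geq\int_{\mathcal R}\Big(Q(t)+\frac{t^2b(\mu(t))^2}{Q(t)}\Big)dt=\int_S\Big(wf'^2+\frac{f^2b^2}w\Big)ds.
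\]
Together with \eqref{eq:lower}, this proves the proposition.
\end{proof}

\section{Proof of Theorem \ref{keytool}}
We first record the existence of minimizers and their equations.

\begin{lemma}\label{existence}
Let $w$ be admissible and $\nu>0$. Then $m_\nu(w)$ is finite and is attained by a pair with $f\geq0$. For every such minimizer, $wf'$ and $b'$ are locally absolutely continuous on $(0,\infty)$, we have $f>0$ and $b>0$ there, and
\begin{equation}\label{eq:EL}
(wf')'=\frac{fb^2}w-\frac\lam2f(1-f^2),\qquad b''=\frac{f^2b}w.
\end{equation}
\end{lemma}

\begin{proof}
The pair $f=\min\{s,1\}$, $b=\nu(1-s)_+$ has finite energy. Replacing $f$ by $\min\{|f|,1\}$ does not increase $F_w$, so there is a minimizing sequence with $0\leq f_k\leq1$. The functions $f_k$ are bounded in $H^1$ on compact subintervals of $(0,\infty)$, and the $b_k$ are bounded in $H^1$ on compact subintervals of $[0,\infty)$. A subsequence converges weakly and uniformly on these intervals. The limit belongs to $X_\nu$, and it is a minimizer by weak lower semicontinuity and Fatou's lemma. Compactly supported variations give \eqref{eq:EL} and the stated regularity.

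Suppose that $f(s_0)=0$ for some $s_0>0$. The continuous function $wf'$ must vanish at $s_0$, since otherwise $f$ would change sign. The first equation in \eqref{eq:EL} is a linear system for $(f,wf')$ with locally bounded coefficients. Hence $f\equiv0$, which contradicts $1-f^2\in L^2(0,\infty)$. The pair $(f,|b|)$ is also a minimizer, and the same argument applied to the second equation shows that $|b|$ has no zero. As $b(0)=\nu>0$, we get $b>0$.
\end{proof}

The next estimate is where the assumption $\lam<1$ is used.

\begin{lemma}\label{keyestimate}
Let $w$ be admissible, and let $(f,b)$ be a minimizer of $F_w$ in $X_\nu$ with $f\geq0$. Then
\begin{equation}\label{eq:key}
wf'>fb\quad\text{on }(0,\infty).
\end{equation}
Moreover, $f$ increases strictly from $0$ to $1$, the function $b$ is positive and decreasing, and $b'$ is bounded and tends to $0$ at infinity.
\end{lemma}

\begin{proof}
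Introduce the continuous functions
\[
P=wf'-fb,\qquad \zeta=-b'-\frac\lam2(1-f^2),\qquad Z=\lam P-(1-\lam)fb.
\]
By \eqref{eq:EL},
\begin{align}
P'&=\frac{fb^2}w-\frac\lam2f(1-f^2)-f'b-fb'=-\frac bwP+f\zeta,\label{eq:P}\\
\zeta'&=-\frac{f^2b}w+\lam ff'=\frac fwZ.\label{eq:zeta}
\end{align}
Since the energy is finite,
\begin{equation}\label{eq:finite}
\int_0^\infty\frac{P^2}w\,ds<\infty,\qquad\int_0^\infty\zeta^2ds<\infty.
\end{equation}
Since $0<\lam<1$ and $fb>0$, we have $Z<0$ at every point of $(0,\infty)$ where $P\leq0$.

Assume that $P(s_0)\leq0$ for some $s_0>0$. Let $(s_-,s_+)\subset(0,\infty)$ be the maximal interval containing $s_0$ on which $Z<0$. By \eqref{eq:zeta}, $\zeta$ is strictly decreasing on this interval. Put $G(s)=\int_{s_0}^sb/w$. Then \eqref{eq:P} becomes
\[
(e^GP)'=e^Gf\zeta.
\]

Suppose first that $\zeta(s_0)\leq0$. Then $\zeta<0$ on $(s_0,s_+)$, so $e^GP$ decreases and $P<0$ there. If $s_+$ were finite, we would have $P(s_+)\leq0$ and hence $Z(s_+)<0$, against the maximality of the interval. Thus $\zeta$ is negative and decreasing on $(s_0,\infty)$. This contradicts \eqref{eq:finite}.

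Suppose next that $\zeta(s_0)>0$. Then $\zeta>0$ on $(s_-,s_0)$, so $e^GP$ is strictly increasing and $P<0$ there. As before, maximality forces $s_-=0$. Hence $e^GP\leq-\delta$ on $(0,s_0/2)$ for some $\delta>0$. On this interval $G\leq0$, so $P\leq-\delta$. Because $w\leq Cs$ near $0$, this again contradicts \eqref{eq:finite}. We have proved \eqref{eq:key}.

In particular $f$ is strictly increasing. It tends to $1$ at infinity because $1-f^2\in L^2$. It tends to $0$ at $0$ because $f^2b^2/w$ is integrable, $b(0)>0$ and $w\leq Cs$ near $0$. Finally, $b''>0$ and $b'\in L^2$, so $b'$ increases to $0$. The function $b''=f^2b/w$ is integrable near $0$, so $b'$ is bounded.
\end{proof}

\begin{proof}[Proof of Theorem \ref{keytool}]
We may assume that $h=\log(\tilde w/w)$ does not vanish almost everywhere. We have $0\leq h\leq\log C$. For $\tau\in[0,1]$ put $m(\tau)=m_\nu(e^{\tau h}w)$. All these weights are admissible, and
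\[
m(\tau')\leq C^{|\tau-\tau'|}m(\tau).
\]
Hence $m$ is continuous.

Fix $\tau\in(0,1]$, write $v=e^{\tau h}w$, and let $(f,b)$ be a minimizer of $F_v$ with $f\geq0$. Since $h$ is bounded, we may differentiate under the integral sign. By Lemma \ref{keyestimate},
\[
\frac{d}{d\sigma}\Big|_{\sigma=0}F_{e^{\sigma h}v}(f,b)=\frac12\int_0^\infty\frac hv\,\big((vf')^2-(fb)^2\big)ds>0.
\]
Therefore $m(\tau+\sigma)\leq F_{e^{\sigma h}v}(f,b)<m(\tau)$ for all small $\sigma<0$. So the minimum of $m$ on $[0,1]$ is attained only at $\tau=0$. In particular $m(0)<m(1)$.
\end{proof}

The weight \eqref{eq:w} need not be admissible. We remove this restriction by truncation.

\begin{corollary}\label{general}
Let $c\geq0$ and let $w:(0,\infty)\to(0,\infty]$ be measurable, with $w\geq w_c$. Let $(f,b)\in X_\nu$ satisfy $0\leq f\leq1$, $f(0^+)=0$, and $f'=0$ almost everywhere on $\{w=\infty\}$. Then
\[
F_w(f,b)\geq m_\nu(w_c),
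\]
and equality holds only if $w=w_c$ almost everywhere.
\end{corollary}

\begin{proof}
Assume that $F_w(f,b)<\infty$. Fix a smooth function $\eta$ with $0\leq\eta\leq1$, $\eta=1$ on $[0,1]$ and $\eta=0$ on $[2,\infty)$. For $0<\delta<1$ and $R>1$ put
\[
f_\delta=\frac{(f-\delta)_+}{1-\delta},\qquad b_R(s)=\eta(s/R)\,b(s).
\]
Then
\[
f_\delta\leq f,\qquad|f_\delta'|\leq\frac{|f'|}{1-\delta},\qquad 0\leq1-f_\delta^2\leq\frac{1-f^2}{1-\delta},\qquad|b_R|\leq|b|.
\]
Hardy's inequality gives $(b-\nu)/s\in L^2(0,\infty)$. Thus $\int_R^{2R}b^2s^{-2}ds\to0$, and so $b_R'\to b'$ in $L^2$ as $R\to\infty$. It follows that
\begin{equation}\label{eq:trunc}
\limsup_{R\to\infty}F_w(f_\delta,b_R)\leq(1-\delta)^{-2}F_w(f,b).
\end{equation}

For $k\geq2$ the weight $v_k=\min\{w,kw_c\}$ is admissible. It satisfies $v_2\leq v_k\leq kv_2$ and $1/v_k\leq1/w+1/(kw_c)$. By Theorem \ref{keytool},
\[
m_\nu(v_2)\leq m_\nu(v_k)\leq F_{v_k}(f_\delta,b_R)\leq F_w(f_\delta,b_R)+\frac1{2k}\int_0^\infty\frac{f_\delta^2b_R^2}{w_c}\,ds.
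\]
The last integral is finite, since $f_\delta b_R$ has compact support in $(0,\infty)$. Let $k\to\infty$, then $R\to\infty$, then $\delta\to0$. By \eqref{eq:trunc} we obtain $F_w(f,b)\geq m_\nu(v_2)$. Theorem \ref{keytool} also gives $m_\nu(v_2)\geq m_\nu(w_c)$, with equality only if $v_2=w_c$ almost everywhere, that is, only if $w=w_c$ almost everywhere.
\end{proof}

\section{Proofs of the main theorems}
We begin with Theorem \ref{surface}, which contains all of Theorem \ref{plane} except the uniqueness of the profile. In the first two subsections $\nu=2\pi N$.

\subsection{Proof of Theorem \ref{surface}}
\begin{proof}
\emph{The inequality.} Proposition \ref{reduction} and Corollary \ref{general} give
\begin{equation}\label{eq:two}
E(\phi,A)\geq F_w(f,b)\geq m_\nu(w_c),\qquad(\phi,A)\in\mathcal C_N(M).
\end{equation}

\emph{Attainment.} Let $(f,b)$ be any minimizer of $F_{w_c}$ with $f\geq0$, and define $(\phi,A)$ on $\H_c^2$ by \eqref{eq:vortex}. Then $B=-b'$ and $|d_A\phi|^2=w_cf'^2+f^2b^2/w_c$, so $E(\phi,A)=m_\nu(w_c)$. By Lemma \ref{keyestimate}, $\phi$ is bounded, $|\phi|\to1$ at infinity, and $b'$ is bounded. Hence $A$ is locally Lipschitz and $\phi\in H^1_{\rm loc}$. Also $d^*A=0$.

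Away from $x_0$, the equations \eqref{eq:EL} are the Ginzburg--Landau equations
\[
d_A^*d_A\phi=\frac\lam2(1-|\phi|^2)\phi,\qquad d^*dA=\operatorname{Im}(\bar\phi\,d_A\phi).
\]
A point has zero capacity, so they hold weakly on $\H^2_c$. In the gauge $d^*A=0$ this system is elliptic, and $(\phi,A)$ is smooth by elliptic regularity. Thus $(\phi,A)$ is a symmetric $N$-vortex in $\mathcal C_N(\H_c^2)$. Together with \eqref{eq:two}, this shows that
\begin{equation}\label{eq:value}
E_N(c)=m_{2\pi N}(w_c),
\end{equation}
that the infimum is attained, and that \eqref{eq:main} holds.

\emph{Equality.} Suppose that $(\phi,A)\in\mathcal C_N(M)$ has energy $E_N(c)$. We use the notation of Section 2. Both inequalities in \eqref{eq:two} are equalities. By Corollary \ref{general}, $w=w_c$ almost everywhere, and so $(f,b)$ minimizes $F_{w_c}$. By Lemma \ref{keyestimate} and \eqref{eq:EL}, $f$ is an increasing bijection from $[0,\infty)$ onto $[0,1)$, smooth and with $f'>0$ on $(0,\infty)$. Its inverse is $\mu$. Equality holds in \eqref{eq:chain} for almost every $t$. For these $t$, the function $|\na\rho|$ is constant on $\{\rho=t\}$, with value
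\[
\frac{L(t)}{\mu'(t)}=\frac{\sqrt{w_c(\mu(t))}}{\mu'(t)}.
\]

Let $r(s)$ be the radius of the disc of area $s$ in $\H_c^2$, so that $r'=w_c^{-1/2}$. On $\{\rho<1\}$ define $u=r(\mu(\rho))$. This function is continuous, and smooth where $\rho>0$. We have just seen that $|\na u|=1$ on almost every level set. A point of $\{0<\rho<1\}$ at which $\na\rho\neq0$ is a limit of points on such level sets. Hence $|\na u|\leq1$ throughout $\{0<\rho<1\}$.

Let $x_0$ be a zero of $\phi$. Along a geodesic issuing from $x_0$ we get $u\leq\operatorname{dist}(x_0,\cdot)$, for as long as $\rho<1$. Since $u\to\infty$ when $\rho\to1$, the geodesic never leaves $\{\rho<1\}$. Thus $\rho<1$ on $M$, and for every $R>0$ the set $\{u<R\}$ contains the geodesic disc $D(x_0,R)$. By the definition of $u$, the area of $\{u<R\}$ is that of a disc of radius $R$ in $\H^2_c$. G\"unther's theorem now shows that $K\equiv-c^2$ and that $\{u<R\}\setminus D(x_0,R)$ is a null set. By continuity $u=\operatorname{dist}(x_0,\cdot)$. In other words, $M=\H_c^2$ and $\rho=f(s)$ in polar coordinates about $x_0$.

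Equality also holds in \eqref{eq:current} for almost every $t$. On the corresponding circles, $j$ has no normal component and its tangential component is constant. By \eqref{eq:circ} and continuity,
\[
j=\frac{b(s)}{2\pi}\,d\vartheta\quad\text{on }M\setminus\{x_0\}.
\]
Let $(\phi_N,A_N)$ be the smooth vortex \eqref{eq:vortex} built from $(f,b)$. It has the same modulus and the same form $j$ as $(\phi,A)$. Hence $\phi/\phi_N$ is unimodular on $M\setminus\{x_0\}$, and the differential of its phase is $A-A_N$. This one-form is smooth and closed on $M$, so it equals $d\chi$ for a smooth function $\chi$. After adding a constant to $\chi$, we have $(\phi,A)=(e^{i\chi}\phi_N,A_N+d\chi)$.
\end{proof}

\subsection{Proof of Theorem \ref{plane}}
\begin{proof}
By the preceding proof with $c=0$, minimizers exist. Each of them is gauge equivalent to a vortex \eqref{eq:vortex} whose profile $(f,b)$ minimizes $F_{w_0}$ and has $f\geq0$. It remains to show that there is only one such profile.

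The first two terms of $F_{w_0}$ are invariant under the dilations $s\mapsto\sigma s$. Minimality with respect to $\sigma$ therefore gives, for every minimizer,
\begin{equation}\label{eq:virial}
\int_0^\infty b'^2ds=\frac\lam4\int_0^\infty(1-f^2)^2ds.
\end{equation}
Let $(f,b)$ and $(\tilde f,\tilde b)$ be two minimizers with $f,\tilde f\geq0$. Then $b,\tilde b>0$ by Lemma \ref{existence}. Put
\[
f_1=\max\{f,\tilde f\},\quad b_1=\min\{b,\tilde b\},\qquad f_2=\min\{f,\tilde f\},\quad b_2=\max\{b,\tilde b\}.
\]
We have $f_1^2b_1^2+f_2^2b_2^2\leq f^2b^2+\tilde f^2\tilde b^2$ pointwise, and the sums of the other terms in \eqref{eq:F} are unchanged. Hence $(f_1,b_1)$ and $(f_2,b_2)$ are minimizers too. In particular $0<f_2\leq f_1<1$ and $b_1'',b_2''>0$.

Integrate by parts. The boundary terms vanish by Lemma \ref{keyestimate} and because $b_1(0)=b_2(0)$. Using \eqref{eq:virial}, we find
\[
0\leq\int_0^\infty(b_2-b_1)(b_1''+b_2'')\,ds=\int_0^\infty(b_1'^2-b_2'^2)\,ds
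=\frac\lam4\int_0^\infty\big((1-f_1^2)^2-(1-f_2^2)^2\big)ds\leq0.
\]
It follows that $b_1=b_2$ and $f_1=f_2$, that is, $(f,b)=(\tilde f,\tilde b)$.
\end{proof}

\subsection{Proof of Corollary \ref{binding}}
\begin{proof}
For $(f,b)\in X_{2\pi N}$ put $\hat f(s)=f(Ns)$ and $\hat b(s)=b(Ns)/N$. This defines a bijection from $X_{2\pi N}$ onto $X_{2\pi}$, and
\[
F_{w_c}(f,b)=N\,F_{\hat w}(\hat f,\hat b),\qquad\text{where}\quad\hat w(s)=\frac{w_c(Ns)}{N^2}=\frac{4\pi s}N+c^2s^2.
\]
By \eqref{eq:value},
\[
\frac{E_N(c)}N=m_{2\pi}\Big(\frac{4\pi s}N+c^2s^2\Big).
\]
For fixed $c$ these weights are admissible, comparable with each other, and strictly decreasing in $N$. Theorem \ref{keytool} shows that $E_N(c)/N$ is strictly decreasing in $N$. Consequently
\[
E_{N_1+N_2}(c)=\sum_{i=1}^2N_i\,\frac{E_{N_1+N_2}(c)}{N_1+N_2}<E_{N_1}(c)+E_{N_2}(c).
\]
Finally, let $0\leq c'<c$. Apply Theorem \ref{surface}, with the curvature bound $-c'^2$, to a minimizer on $\H_c^2$. Since $\H_c^2$ is not isometric to $\H^2_{c'}$, we get $E_N(c)>E_N(c')$.
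\end{proof}

\end{document}
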